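# The critical-mass trichotomy for degenerate Keller–Segel equations without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the dynamics of aggregation–diffusion equations in the fair-competition regime, for the Newtonian kernel and all less singular Riesz kernels in dimension $d\ge3$. No symmetry, smallness or sign of the energy is assumed. Above the critical mass no solution is global. Below it every global solution converges to the unique self-similar solution. At the critical mass every global solution approaches the family of steady states, and one moment of the initial datum decides whether it converges or spreads. The same method proves convergence to equilibrium, up to translations, for the three-dimensional Keller–Segel equation with diffusion exponent $m\ge 3/2$.

## 1. Introduction

Let $d\ge3$, $0<\lambda\le d-2$, $m>1$ and $K(x)=|x|^{-\lambda}/\lambda$. We study
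$$\partial_t\rho=\Delta\rho^m-\operatorname{div}(\rho\,\nabla K*\rho)\quad\text{in }\mathbb R^d.\tag{1}$$
The Newtonian case $\lambda=d-2$ is the degenerate Keller–Segel system. Throughout, the datum $\rho_0\ge0$ is bounded and has mass $M\in(0,\infty)$, finite second moment and centre of mass $0$.

As in [BCL], a *solution* on $[0,T)$ is a nonnegative distributional solution $\rho\in C([0,T);L^1)$ with $\rho\in L^\infty((0,t)\times\mathbb R^d)$ and $\rho^m\in L^2(0,t;H^1)$ for all $t<T$. It is *global* if $T=\infty$. Put $p(\rho)=\frac m{m-1}\rho^{m-1}$ and
$$E=\frac1{m-1}\int\rho^m,\qquad W=\frac12\int\rho\,K*\rho,\qquad F=E-W,\qquad I=\int|x|^2\rho .$$

The *fair-competition regime* of Calvez, Carrillo and Hoffmann [CCH1] is $m=1+\lambda/d$. (Their $k$ is $-\lambda$, and their parameter $\chi$ plays the role of the mass.) The critical mass $M_c$ is defined by the sharp inequality
$$W[f]\le(\|f\|_1/M_c)^{2-m}E[f].\tag{2}$$
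For $a\ge0$, an *$a$-profile* is a continuous, compactly supported, radially nonincreasing $f\not\equiv0$ such that, for some constant $\gamma$,
$$p(f)=\big(K*f-\tfrac a2|x|^2-\gamma\big)_+ .$$
Set $n=\lambda+2$ and $R(t)=(1+nt)^{1/n}$. A $0$-profile is a steady state, and a $1$-profile $f$ gives the self-similar solution $R^{-d}f(x/R)$.

By [BCL] and [CCH1, Section 3], densities of mass $M_c$ with $F=0$ exist, and each is a translate of a $0$-profile. We fix such a profile $U$, dilated so that its support is $\overline B_1$.

### Previous results

For the Newtonian kernel, Blanchet, Carrillo and Laurençot [BCL] proved that solutions are global if $M\le M_c$ and blow up if $F[\rho_0]<0$. Solutions are unique and continue as long as they stay bounded [BRB]. Three questions were left open in [BCL]:

1. Do all solutions with $M>M_c$ blow up?
2. Does the self-similar solution attract all solutions with $M<M_c$?
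3. What happens as $t\to\infty$ when $M=M_c$?

The known answers need radial symmetry or small mass. Bedrossian and Kim [BK] proved blow-up of radial solutions, and the survey [CCY] records the non-radial case as open. Yao [Y] proved convergence for compactly supported radial data with $M\le M_c$, and for non-radial data of small mass. Even the decay $\|\rho(t)\|_\infty\lesssim1/t$ for all $M<M_c$ is stated as a conjecture in [LM]. Uniqueness of profiles, asked in [CCH1], was known for $\lambda\ge d-2$ [CCH2, CGHMV]. The general uniqueness theorem of [DYY] requires $m\ge2$.

For the Newtonian kernel with $m>2-2/d$, convergence to equilibrium was known for radial data [KY] and in dimension two [CHVY]. The problem in dimension $d\ge3$ is listed as open in [LM]. The obstacle is escape of mass to infinity, which Shu [S] excluded for classes of weakly confining kernels and symmetric data in dimensions one and two.

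### New results

**Theorem 1.** *Let $d\ge3$, $0<\lambda\le d-2$ and $m=1+\lambda/d$.*

*(i) If $M>M_c$, there is no global solution.*

*(ii) If $M<M_c$, every global solution satisfies $R(t)^d\rho(t,R(t)\,\cdot)\to f_M$ in $L^1\cap L^\infty$, where $f_M$ is the unique $1$-profile of mass $M$.*

*(iii) If $M=M_c$, then for every global solution there is a nondecreasing function $\ell(t)=o(t^{1/n})$ such that $\ell(t)^d\rho(t,\ell(t)\,\cdot)\to U$ in $L^1\cap L^\infty$. Moreover,*
$$\ell\text{ is bounded}\iff\int|x|^{\lambda+2}\rho_0<\infty .$$
*So $\rho(t)$ converges to a steady state if this moment is finite, and $\|\rho(t)\|_\infty\to0$ otherwise.*

For $\lambda=d-2$ this answers all three questions. For $\lambda<d-2$ the theorem applies to every solution in the class above, and we do not revisit the Cauchy problem.

**Theorem 2.** *Let $d=3$, $\lambda=1$ and $m\ge3/2$. Let $U_M$ be the radial minimiser of $F$ of mass $M$. For every $\rho_0$ there are points $z(t)$ such that $\rho(t,z(t)+\cdot)\to U_M$ in $L^1\cap L^\infty$.*

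We do not obtain rates of convergence. In Theorem 2 we leave open the range $4/3<m<3/2$, higher dimensions, and the convergence of $z(t)$.

The main tool is an identity on the horizontal chords of the graph of $\rho$ (Section 3). It is an infinitesimal form of continuous Steiner symmetrisation, as used in [Br, CHVY, S]. In this form it survives weak limits, even at scales where mass concentrates.

## 2. Preliminaries

**Regularity.** Let $\rho\geq0$ be a bounded weak solution of $\partial_t\rho=\Delta\rho^m+\operatorname{div}(\rho b)$ in $(-1,0]\times B_1$, with $b$ bounded. Then $\rho$ is Hölder continuous in $(-\frac14,0]\times B_{1/2}$, with a modulus depending only on $d$, $m$ and the bounds [HZ, Theorem A]. Since $\lambda+1<d$, a local bound on a solution of (1) and its total mass bound the drift in a smaller cylinder. So *locally bounded families of solutions of mass $M$ are locally equicontinuous*.

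**Moments.** Symmetrising the interaction term gives $\frac d{dt}\int\psi\rho=\mathcal V[\nabla\psi]$, where
$$\mathcal V[\zeta]=\int\rho^m\operatorname{div}\zeta-\frac12\iint\frac{(\zeta(x)-\zeta(y))\cdot(x-y)}{|x-y|^{\lambda+2}}\rho(x)\rho(y).\tag{3}$$
Mass and centre of mass are conserved. Both $\rho$ and $\nabla K*\rho$ are bounded locally in time. Gronwall's lemma for truncated weights therefore shows that a moment is finite at one time if and only if it is finite at all times. This justifies the polynomially growing test functions used below.

For $g\ge0$ nondecreasing and vanishing on $[0,2r]$, the field $\zeta_g=g(|x|)x/|x|$ is the gradient of a convex function. The double integral in (3) then has a nonnegative integrand. Keeping only pairs with one point in $B_r$ gives
$$\mathcal V[\zeta_g]\le\int\rho^m\operatorname{div}\zeta_g-c\Big(\int_{B_r}\rho\Big)\int\frac{g(|x|)}{|x|^{\lambda+1}}\rho .\tag{4}$$

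**Energy.** Define $v$ by $\rho v=\rho\nabla K*\rho-\nabla\rho^m$, and put $D=\int\rho|v|^2$. Then $F$ is absolutely continuous in time and $F'=-D$. This is standard. One tests (1) with $(p(\rho)-p(\varepsilon))_+$, a Lipschitz function of $\rho^m$, and Young's inequality bounds $\iint_{\rho>\varepsilon}|\nabla\rho^m|^2/\rho$ uniformly. One then lets $\varepsilon\to0$ and subtracts the identity obtained by testing with $K*\rho$.

Call a density *admissible* if it is continuous and bounded, has finite mass and second moment, and satisfies $\rho^m\in W^{1,1}$ and $D<\infty$. A solution is admissible at almost every time. For admissible $\rho$ and Lipschitz $\zeta$ we have $\mathcal V[\zeta]=\int\rho\,v\cdot\zeta$.

## 3. Chords

Fix a unit vector $e$ and write $x_e=x\cdot e$. Identify the segment $J=\{z+se:|s|\le l\}$ with $(z,l)\in X=\mathbb R^d\times[0,\infty)$. Let $\langle g\rangle_J$ be the mean of $g$ on $J$, equal to $g(z)$ if $l=0$. For a radial kernel $\Phi$ with $\Phi'(r)<0$ for $r>0$, set
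$$\Gamma_\Phi(J,J')=-\big\langle\langle\partial_e\Phi(x-y)\rangle_{x\in J}\big\rangle_{y\in J'} .$$
For singular $\Phi$ we only need segments on different lines. We claim that
$$\Gamma_\Phi(J,J')\text{ has the same sign as }(z-z')_e .\tag{5}$$
Indeed, $x-y=z-z'+se$, where $s$ has an even unimodal law. Such a law is a mixture of uniform laws on intervals $[-b,b]$. Each contributes $\frac1{2b}[\Phi(z-z'-be)-\Phi(z-z'+be)]$, or $-\partial_e\Phi(z-z')$ if $b=0$. Both have the stated sign.

Let $\rho$ be admissible. On almost every line parallel to $e$, the function $\rho^m$ is absolutely continuous and tends to zero at infinity. For $0<h<\rho(x)$, let the *chord* $J(x,h)$ be the closure of the component of $\{\rho>h\}\cap(x+\mathbb Re)$ containing $x$. Let $\pi$ be the image of $dx\,dh$ under $(x,h)\mapsto J(x,h)$. By Fubini's theorem,
$$\int g\rho=\int_X\langle g\rangle_J\,d\pi(J).\tag{6}$$
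Along a chord, $v_e=\partial_e(K*\rho-p(\rho))$, and $p(\rho)$ takes the same value at both ends. Hence, for $\pi$-almost every $J$,
$$\langle v_e\rangle_J=\langle\partial_eK*\rho\rangle_J=-\int_X\Gamma_K(J,J')\,d\pi(J').\tag{7}$$
The pressure has disappeared from this identity.

**Lemma 3.** *Let $a\in\{0,1\}$. Let $\rho_k$ be admissible densities of mass $M$ with $\int\rho_k|v_k-ax|\to0$ and $\rho_k\to\mu\ne0$ vaguely. Then $\mu=\alpha\delta_{x_0}+f(|x-x_0|)\,dx$ with $\alpha\geq0$ and $f$ nonincreasing. If $a=1$, then $x_0=0$.*

*Proof.* Multiply (7) by $\tanh z_e$, integrate, and use the antisymmetry of $\Gamma_K$:
$$\frac12\iint(\tanh z_e-\tanh z'_e)\,\Gamma_K\,d\pi_kd\pi_k+a\int z_e\tanh z_e\,d\pi_k\le\int\rho_k|v_k-ax| .$$
Let $K_1=(1+|x|^2)^{-\lambda/2}/\lambda$. Since $K-K_1$ is radially decreasing, (5) allows us to replace $K$ by $K_1$. Both integrands are then continuous and nonnegative.

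Pass to a vague limit $\pi$ of $\pi_k$. For $g\in C_c$, the function $\langle g\rangle_J$ vanishes at infinity on $X$, so $\pi$ represents $\mu$ as in (6). By lower semicontinuity, both terms on the left vanish for $\pi$. By (5), $\pi$ is carried by a set $\{z_e=b(e)\}$, with $b(e)=0$ if $a=1$.

Thus $\mu$ is symmetric about the hyperplane $\{x_e=b(e)\}$. For every Gaussian $\Phi$, (5) also shows that $\partial_e(\Phi*\mu)$ has the sign of $b(e)-x_e$. A maximum point $x_0$ of $\Phi*\mu$ therefore lies on all these hyperplanes. So every Gaussian mollification of $\mu$ is radially decreasing about $x_0$. Letting the variance tend to zero proves the lemma. ∎

## 4. Profiles

In Sections 4–8 we take $m=1+\lambda/d\in(1,2)$. Write $\mathsf M_\sigma(r)=\int_{B_r}\sigma$. For radial $\sigma\in L^1\cap L^\infty$,
$$\mathsf M_\sigma\ge0\ \Longrightarrow\ (K*\sigma)'(r)\le0\quad(r>0),\tag{8}$$
with strict inequality if $\mathsf M_\sigma>0$ on $(0,\infty)$. To see this, write
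$$-|\partial B_r|\,(K*\sigma)'(r)=\int\sigma\,\big(1_{B_r}*(-\Delta K)\big).$$
Here $-\Delta K$ is a positive multiple of $\delta_0$ or of $|x|^{-\lambda-2}$. So the last factor is radially nonincreasing, hence a superposition of indicators of centred balls.

The next proof is a sliding version of the mass comparison in [KY].

**Proposition 4.** *The $0$-profiles are exactly the dilates $s^dU(s\,\cdot)$. Every $1$-profile has mass less than $M_c$, and there is at most one of each mass.*

*Proof.* Let $f$ be an $a$-profile and $g$ a $b$-profile with $\|g\|_1\ge\|f\|_1$. Then $g_s=s^dg(s\,\cdot)$ is a $bs^n$-profile. The inequality $\mathsf M_{g_s}\ge\mathsf M_f$ fails for small $s$. It holds for large $s$, because $\mathsf M_{g_s}$ is concave in $r^d$, $g$ has compact support and $f$ is bounded. Let $s$ be the least value for which it holds. We claim that
$$bs^n\ge a\ \Longrightarrow\ g_s=f.\tag{9}$$

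Put $h=g_s$, and write the profile equations as $p(f)=(u_f)_+$ and $p(h)=(u_h)_+$. By (8), $u_h-u_f$ is radially nonincreasing. If $h(0)\le f(0)$, then $h\le f$, and comparing masses gives $h=f$.

Suppose $h(0)>f(0)$, and let $r_h$ be the radius of the support of $h$. If $\mathsf M_h(r_0)=\mathsf M_f(r_0)$ for some $r_0\in(0,r_h]$, then $h<f$ somewhere in $B_{r_0}$. Hence $u_f(r_0)>u_h(r_0)\ge0$, so $f(r_0)>h(r_0)$. Then $\mathsf M_h<\mathsf M_f$ just beyond $r_0$, which is false. Therefore $\mathsf M_h\ge(1+\varepsilon)\mathsf M_f$ on $(0,r_h]$ for some $\varepsilon>0$. Since $\mathsf M_f(\kappa r)\le\kappa^d\mathsf M_f(r)$ for $\kappa\ge1$, we could decrease $s$. This contradiction proves (9).

A profile determines its parameter. Taking $f=U$ in (9) shows that a profile of mass at least $M_c$ is a dilate of $U$ and has parameter $0$. Taking $g=U$ shows that a $0$-profile of mass at most $M_c$ is a dilate of $U$. Finally, for two $1$-profiles of equal mass, (9) excludes $s>1$. So $\mathsf M_g\ge\mathsf M_f$, and by symmetry $f=g$. ∎

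## 5. Compactness for global solutions

Let $\rho$ be a global solution. Equation (1) is invariant under $\rho\mapsto r^d\rho(r^nt,rx)$. This scaling multiplies $v$, $F$ and $D$ by $r^{\lambda+1}$, $r^\lambda$ and $r^{2\lambda+2}$ respectively.

By (3), $\mathcal V[x]=\lambda F$, so $I'=2\lambda F$. Since $F$ is nonincreasing and $I\ge0$, it follows that $F\ge0$ at all times. Put $\hat\rho(t)=R^d\rho(t,R\,\cdot)$, with velocity $\hat v$, and
$$\mathcal H=F[\hat\rho]+\tfrac12I[\hat\rho]=R^\lambda F+\tfrac12R^{-2}I .$$
Using $R'=R^{1-n}$ we find
$$\mathcal H'=-R^{-n}\int\hat\rho\,|\hat v-x|^2 .\tag{10}$$
In particular $0\le F\le CR^{-\lambda}$ and $I\le CR^2$.

A *rescaled sequence* is a sequence $\rho_k=r_k^d\rho(t_k,x_k+r_k\,\cdot)$ with $t_k\ge1$ and $r_k\le CR(t_k)$.

**Lemma 5.**

*(a) If a rescaled sequence converges vaguely to $\mu$, it converges locally uniformly on every open set where $\mu$ has no atom.*

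*(b) For every $\eta>0$ there is $\delta>0$ such that $t\ge1$, $r\le R(t)$ and $\int_{B_r(x)}\rho(t)\le\delta$ imply $\rho(t,x)\le\eta r^{-d}$.*

*(c) If the limit in (a) has no atom and has mass $M$, the convergence holds in $L^1\cap L^\infty$.*

*Proof.* Write $Q_r(t,x)=[t-r^n,t]\times\overline B_r(x)$. We first show that, for small $\delta$ and all $t\ge1$,
$$r\le\delta R(t),\quad\int_{B_r(x)}\rho(t)\le\delta\quad\Longrightarrow\quad\rho\le r^{-d}\text{ on }Q_{r/4}(t,x).\tag{11}$$
Use a cutoff at scale $r$ and the bound $\int_{t/2}^tD\le CR(t)^{-\lambda}$. For $s\in[t-r^n,t]$ this gives
$$\int_{B_{r/2}(x)}\rho(s)\le\delta+\frac Cr\int_s^t\sqrt D\le\delta+C\delta^{\lambda/2}.\tag{12}$$

Rescale so that $r=1$ and $(t,x)=(0,0)$. We use a doubling argument as in [PQS]. On $Q_{1/2}$ let $q(s,y)=\frac12-\max(|y|,|s|^{1/n})$, and let $(s_1,y_1)$ maximise $q^d\rho$. If the conclusion of (11) fails, the maximum exceeds $4^{-d}$. Define $r_1$ by $r_1^d\rho(s_1,y_1)=8^{-d}$. Then $r_1<q(s_1,y_1)/2$, so $\rho\le2^d\rho(s_1,y_1)$ on $Q_{r_1}(s_1,y_1)$.

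Rescaling this cylinder to $Q_1$ gives a solution of mass $M$ that is bounded by $1$ on $Q_1$ and equals $8^{-d}$ at the vertex. By equicontinuity, its mass in $B_1$ at the top time is at least some $c(M)>0$. For small $\delta$ this contradicts (12), which proves (11).

A point that is not an atom of $\mu$ is the centre of arbitrarily small closed balls of $\mu$-mass less than $\delta$. So (11) and equicontinuity give (a). If (b) failed, some rescaled sequence would have vanishing mass in $B_1$ and $\rho_k(0)>\eta$, contrary to (a). In (c) the sequence is tight, so (b) makes it uniformly small outside a large ball, and (a) applies inside. ∎

**Lemma 6.** *If a rescaled sequence satisfies the hypotheses of Lemma 3, then $\mu$ is a point mass at $x_0$ or an $a$-profile centred at $x_0$.*

*Proof.* Take $x_0=0$ and suppose $f\not\equiv0$. By Lemma 5(a), $\rho_k$ and $\nabla K*\rho_k$ converge locally uniformly away from $0$. Hence $\nabla f^m=f\,(\nabla K*\mu-ax)$ there. The set $\{f>0\}\setminus\{0\}$ is connected, so on it
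$$p(f)=K*\mu-\tfrac a2|x|^2-\gamma .$$
If $\alpha>0$, then $f\ge c|x|^{-\lambda/(m-1)}=c|x|^{-d}$ near $0$, which is not integrable. So $\alpha=0$, and $f$ is continuous everywhere by Lemma 5(a).

If $f>0$ everywhere, letting $|x|\to\infty$ gives $a=\gamma=0$. Then $f\ge c|x|^{-d}$ at infinity, which is again impossible. So $f$ has compact support. The right side above is radially decreasing by (8), so $f$ is an $a$-profile. ∎

Call $t_k\to\infty$ a sequence of *good times* if $\rho(t_k)$ is admissible and $\int\hat\rho\,|\hat v-x|^2\to0$ along $t_k$. By (10), for any $s_k\to\infty$ there are good times $t_k\in[s_k,2s_k]$. The family $\hat\rho(t)$ is tight. Lemma 6 and Proposition 4 therefore give, along good times,
$$M\ge M_c\ \Longrightarrow\ \hat\rho(t_k)\to M\delta_0\text{ narrowly}.\tag{13}$$

## 6. Supercritical and subcritical mass

**Proof of Theorem 1(i).** Suppose $\rho$ is global and $M>M_c$. Let $\hat\rho_k=\hat\rho(t_k)$ along good times. Fix $\eta>0$, and take $\delta<\min(M-M_c,M/2)$ as in Lemma 5(b). Choose $r_k$ and $x_k$ such that
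$$\int_{B_{r_k}(x_k)}\hat\rho_k=\sup_x\int_{B_{r_k}(x)}\hat\rho_k=M-\delta .$$
By (13), $r_k\to0$ and $x_k\to0$. Let $\rho_k=r_k^d\hat\rho_k(x_k+r_k\,\cdot)$. Since $\int\hat\rho_k|\hat v_k|$ is bounded, $\int\rho_k|v_k|\le Cr_k^{\lambda+1}$.

Pass to a vague limit $\mu$ of $\rho_k$. It satisfies $\mu(\overline B_1)\ge M-\delta>M_c$. By Lemma 6 with $a=0$ and Proposition 4, $\mu$ is a point mass in $\overline B_1$. By the choice of $r_k$, its mass is exactly $M-\delta$. By (13) there are $S_k\to\infty$ with $S_kr_k\to0$ and $\int_{|x|>S_k}\rho_k\to0$. Consequently
$$\int_{3<|x|<S_k}\rho_k\to\delta .$$

We show that pressure cannot hold this mass against the attraction of the core. Let $g(s)=\min((s-2)_+,S_k)^{\lambda+1}$. Then
$$|\mathcal V[\zeta_g]|\le C(S_kr_k)^{\lambda+1}\to0,\qquad\operatorname{div}\zeta_g\le C\min(|x|,S_k)^\lambda1_{|x|>2}.$$
The mass outside $B_1$ is $\delta$, so Lemma 5(b) gives $\rho_k\le C\eta\min(|x|,S_k)^{-d}$ for $|x|>2$. Now (4) with $r=1$ yields, in the limit,
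$$0\le C\eta^{m-1}\delta-cM\delta .$$
The constants depend only on $d$ and $\lambda$, so this is false for small $\eta$. ∎

**Proof of Theorem 1(ii).** By (2) and the bound on $\mathcal H$, $\hat\rho$ is bounded in $L^m$. Its limits therefore have no atoms. By Lemma 6 and Proposition 4, $\hat\rho(t_k)\to f_M$ along good times.

Given any $s_k\to\infty$, take good times $t_k\in[s_k,2s_k]$. We have $\partial_t\hat\rho=-R^{-n}\operatorname{div}(\hat\rho(\hat v-x))$. For $\psi\in C_c^1$, Cauchy–Schwarz and (10) give
$$\Big|\int\psi\,(\hat\rho(s_k)-\hat\rho(t_k))\Big|\le C\|\nabla\psi\|_\infty\big(\mathcal H(s_k)-\mathcal H(2s_k)\big)^{1/2}\to0 .$$
So $\hat\rho(s_k)\to f_M$ vaguely, and Lemma 5(c) concludes the proof. ∎

## 7. A gradient inequality near $U$

Write $p(U)=u_+$ with $u=K*U-\gamma$. Then $u\in C^1$, $u(1)=0$, and $u'<0$ on $(0,\infty)$ by (8). Let $\omega=U^{2-m}/m$, so that $\nabla U=\omega\nabla u$.

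**Lemma 7.** *Let $\sigma=\omega\psi\in L^1(B_1)$, extended by zero, where $\psi-K*\sigma$ is constant in $B_1$. If $\sigma$ is orthogonal to $1,x_1,\dots,x_d$ and $|x|^2$, then $\sigma=0$.*

*Proof.* Iterating Young's convolution inequality shows that $\sigma$ is bounded, so $\psi\in C^1(\overline B_1)$.

We first use the usual Perron–Frobenius argument to show that $\sigma$ is radial. Let $\bar x$ be the reflection of $x$ in $e^\perp$, and let $B^+=B_1\cap\{x_e>0\}$. Both $\psi_o(x)=\psi(x)-\psi(\bar x)$ and the positive function $-\partial_eu$ solve
$$\varphi(x)=\int_{B^+}\big(K(x-y)-K(\bar x-y)\big)\,\omega(y)\varphi(y)\,dy\quad\text{in }B^+ .$$
The kernel in brackets is positive and symmetric. Thus $|\psi_o|$ is a subsolution, and testing against $-\omega\,\partial_eu$ forces equality. So $\psi_o$ has one sign. Since $\int_{B^+}x_e\omega\psi_o=\int x_e\sigma=0$, we get $\psi_o=0$. Hence $\sigma$ is radial.

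Differentiating the dilates of $U$ shows that $\sigma_0=\operatorname{div}(xU)$ solves the same linear equation as $\sigma$. It has mean zero, and $\mathsf M_{\sigma_0}(r)=|\partial B_1|r^dU(r)$. For any radial solution of mean zero, $\mathsf M_\sigma/\mathsf M_{\sigma_0}$ extends continuously to $[0,1]$. Its endpoint values are $\omega(0)\psi(0)/(dU(0))$ and $\psi(1)/u'(1)$.

Let $\kappa$ be the minimum of this ratio, and put $\sigma_1=\sigma-\kappa\sigma_0=\omega\psi_1$. Then $\mathsf M_{\sigma_1}\ge0$, so $\psi_1$ is nonincreasing by (8). If $\sigma_1\ne0$, its zero mean forces $\psi_1(0)>0>\psi_1(1)$ and $\mathsf M_{\sigma_1}>0$ on $(0,1)$. The ratio for $\sigma_1$ would then be positive on $[0,1]$, contrary to the choice of $\kappa$. So $\sigma=\kappa\sigma_0$. Finally $\int|x|^2\sigma_0=-2I[U]\ne0$, which gives $\kappa=0$. ∎

**Proposition 8.** *Fix $b\ge2$ and $\phi\in C_c^\infty$ with $\phi=|x|^2$ on $B_2$. There are $\vartheta\in(\frac12,1)$ and $C$ with the following property. Let $\rho$ be admissible, of mass $M_c$, and close enough to $U$ in $L^1\cap L^\infty$. Suppose that $\rho-U$ is orthogonal to $\phi$ and $\nabla\phi$. Then*
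$$F[\rho]\le C\Big(\int_{|x|>b}\rho+D^{\vartheta}\Big).$$

*Proof.* Put $\sigma=\rho-U$, $P=\rho^m-U^m$ and $Z=\int_{|x|>b}\rho+\sqrt D$. Then
$$\nabla P=\sigma\nabla u+\rho\,\nabla K*\sigma-\rho v,\qquad\text{so}\qquad\|P\|_{W^{1,1}}\le C(\|\sigma\|_1+Z).\tag{14}$$

*Step 1: $\|\sigma\|_1\le CZ$.* Otherwise there are $\rho_k\to U$ in $L^1\cap L^\infty$ with $Z_k=o(\delta_k)$, where $\delta_k=\|\sigma_k\|_1$. We have $P_k=(mU^{m-1}+o(1))\sigma_k$ uniformly. By (14) and Rellich's theorem, a subsequence of $\sigma_k/\delta_k$ converges in $L^1_{\rm loc}(B_1)$ to some $\sigma_\infty$.

To control the region near and beyond $\partial B_1$, fix a small $s>0$. Let $g=0$ on $[0,1-s]$, $g=1$ on $[1-s^2,\infty)$, and $g(r)=\log\frac s{1-r}\big/\log\frac1s$ in between. Multiply the identity in (14) by $\operatorname{sgn}\sigma_k=\operatorname{sgn}P_k$ and integrate against $\zeta_g$:
$$\int g|u'||\sigma_k|\le\int|P_k|\operatorname{div}\zeta_g+\delta_k\big\||\nabla K|*(g\rho_k)\big\|_\infty+CZ_k .$$
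Since $U^{m-1}\le C(1-|x|)_+$, the right side is at most $\delta_k\big(C/\log\frac1s+o(1)\big)$. Also $|u'|\ge c$ on $[\frac12,b]$, and $\int_{|x|>b}|\sigma_k|\le Z_k$. Hence
$$\limsup_k\ \delta_k^{-1}\int_{|x|>1-s^2}|\sigma_k|\le C/\log\tfrac1s .$$

It follows that $\sigma_k/\delta_k\to\sigma_\infty$ in $L^1(\mathbb R^d)$. So $\|\sigma_\infty\|_1=1$, and $\sigma_\infty$ is orthogonal to $1$, $x$ and $|x|^2$. Put $\psi=\sigma_\infty/\omega$. In $B_1$ the limit of (14) reads
$$\nabla(U\psi)=\psi\nabla U+U\nabla K*\sigma_\infty .$$
Thus $\psi-K*\sigma_\infty$ is constant, contradicting Lemma 7.

*Step 2.* Since $F$ is bounded near $U$, we may assume $Z\le1$. We have $|\sigma|^m\le|P|$, so (14), Step 1 and Sobolev's inequality give $\|\sigma\|_q^m\le CZ$ for $q=md/(d-1)$. Interpolating with $\|\sigma\|_1\le CZ$,
$$\int|\sigma|^m\le CZ^{2\vartheta},\qquad2\vartheta:=1+\frac{m-1}{\lambda+1}\in\big(1,\tfrac32\big).$$
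The function $p$ is $(m-1)$-Hölder, $K$ is positive definite, $F[U]=0$ and $\int\sigma=0$. Expanding $F$ about $U$ therefore gives
$$F[\rho]\le C\int|\sigma|^m+\int\rho\,u_- .$$
Here $u_-\le Cg(|x|)$, where now $g(r)=\min((r-1)_+,1)$. By (4) with $r=\frac12$,
$$c\int_{B_b}g\rho\le d\int_{|x|>1}\rho^m+\int_{|x|>1}\rho|v|\le CZ^{2\vartheta}+CZ^{3/2}.$$
So $F[\rho]\le CZ^{2\vartheta}+C\int_{|x|>b}\rho$, which proves the claim. ∎

## 8. Critical mass: proof of Theorem 1(iii)

Let $\rho$ be global with $M=M_c$.

**Step 1: $F/E\to0$.** Along good times, (13) and Lemma 5(b) give $\sup_{|x|>1}\hat\rho_k\to0$. With $g(s)=(s-1)_+$, inequality (4) gives
$$\int|x|(|x|-1)_+\hat\rho_k=\mathcal V[\zeta_g]+o(1)\le d\int_{|x|>1}\hat\rho_k^m+o(1)\to0 .$$
Together with (13), this shows $I[\hat\rho_k]\to0$. Also $\lambda F[\hat\rho_k]=\int\hat\rho_k\hat v_k\cdot x=I[\hat\rho_k]+o(1)$. Since $\mathcal H$ is monotone, $\mathcal H(t)\to0$.

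Half of the mass lies in the ball of radius $\sqrt{2I/M}$, so Hölder's inequality gives $E\ge cI^{-\lambda/2}$. Hence $F/E\le CFI^{\lambda/2}\le C\mathcal H^{1+\lambda/2}\to0$.

**Step 2: approach to the steady states.** Given $t_k\to\infty$, dilate $\rho(t_k)$ by $r_k=E(t_k)^{-1/\lambda}\le CR(t_k)$. The resulting densities have $E[\rho_k]=1$ and $W[\rho_k]\to1$. Since $m>2d/(2d-\lambda)$, the Hardy–Littlewood–Sobolev inequality bounds $\iint|x-y|^{-\lambda'}\rho_k\rho_k$ for some $\lambda'>\lambda$. So the part of $W[\rho_k]$ near the diagonal is uniformly small.

Apply the concentration-compactness lemma [L]. Vanishing would give $W[\rho_k]\to0$. Dichotomy into mass fractions $\alpha$ and $1-\alpha$ would give $\limsup W[\rho_k]\le\max(\alpha,1-\alpha)^{2-m}<1$, by (2). So, after translations, a subsequence converges narrowly to some $f$ of mass $M_c$ with $E[f]\le1=W[f]$.

Then $F[f]=0$, so $f$ is a translated dilate of $U$ by Proposition 4. By Lemma 5(c), the convergence holds in $L^1\cap L^\infty$.

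**Step 3: the scale increases.** Fix $\chi\in C_c^\infty$ equal to $1$ on $B_1$. Let $\phi=|y|^2\chi(y/A)$, with $A\ge2$ to be chosen. For $\tilde\rho=\ell^d\rho(t,z+\ell\,\cdot)$ impose the conditions
$$\int\phi\,\tilde\rho=\int\phi\,U,\qquad\int\nabla\phi\,\tilde\rho=0 .$$
At $\rho=U$ and $(\ell,z)=(1,0)$, their Jacobian in $(\ell,z)$ is $-2\operatorname{diag}(I[U],M,\dots,M)$. Two translated dilates of $U$ that are close in $L^1$ have close relative parameters, so local solutions of these conditions patch together. By Step 2 and the implicit function theorem, for large $t$ we obtain $C^1$ functions $\ell(t)$ and $z(t)$ with $\tilde\rho(t)\to U$ in $L^1\cap L^\infty$.

Write $\tilde F=\ell^\lambda F\to0$, $\tilde D=\ell^{2\lambda+2}D$ and $\varepsilon=\int_{|y|>A}\tilde\rho$. Differentiate the first condition. The term containing $z'$ vanishes by the second, so
$$(2I[U]+o(1))\,\ell^{n-1}\ell'=\mathcal V[\nabla\phi]=2\lambda\tilde F+\mathcal V[\nabla\phi-2y],$$
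where $\mathcal V$ is evaluated at $\tilde\rho$. The field $\nabla\phi-2y$ vanishes on $B_A$, and its Lipschitz constant is independent of $A$. Hence
$$|\mathcal V[\nabla\phi-2y]|\le C\int_{|y|>A}\tilde\rho\,(\tilde\rho^{m-1}+K*\tilde\rho)\le(CA^{-\lambda}+o(1))\,\varepsilon .$$
On the other hand, $\tilde\rho1_{B_A}$ has mass $M_c-\varepsilon$. By (2),
$$\tilde F\ge F[\tilde\rho1_{B_A}]-\int_{|y|>A}\tilde\rho\,K*\tilde\rho\ge\Big(\frac{(2-m)E[U]}{M_c}-CA^{-\lambda}-o(1)\Big)\varepsilon .$$
Fix $A$ large. Then, for large $t$,
$$\varepsilon\le C\tilde F,\qquad c\tilde F\le(\ell^n)'\le C\tilde F.\tag{15}$$

In particular $\ell$ is eventually nondecreasing, and we extend it by a constant to earlier times. Moreover $(\ell^2)'\ge cF=c'I'$, so $I\le C\ell^2$. Conversely,
$$I=\int|z+\ell y|^2\tilde\rho\ge c(|z|^2+\ell^2).$$
Thus $\ell=o(R)$ by Step 1, and $\tilde\rho$ has bounded second moment. Its centre of mass $-z/\ell$ therefore tends to $0$. This proves $\ell^d\rho(t,\ell\,\cdot)\to U$ in $L^1\cap L^\infty$.

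Write $\tau(s)=\int_{|x|>s}\rho(t)$. Since $z/\ell\to0$, (15) gives $\tau(2A\ell)\le C\tilde F$ for large $t$.

**Step 4: a finite $n$-th moment implies that $\ell$ is bounded.** We may assume $F>0$ at all times, since otherwise $\ell$ is eventually constant. Let $L(t)=2A\ell(t)$ and
$$N(t)=\int\big[(|x|-2L)_+^n+(|x|-R)_+^n\big]\rho .$$
Since $\tau(L)\to0$, Lemma 5(b) gives $\rho^{m-1}\le o(1)\min(|x|,R)^{-\lambda}$ uniformly on $|x|>2L$. Using (4), $L'\ge0$, $L=o(R)$ and $R'=R^{1-n}$, we obtain
$$N'\le o(1)\int_{|x|>2L}\Big(1+\frac{|x|}R\Big)^\lambda\rho-c\,\tau(3L)-c\int_{|x|>2R}\Big(\frac{|x|}R\Big)^{\lambda+1}\rho .$$
The last term absorbs the part of the first with $|x|>2R$. So
$$N'\le o(1)\tilde F-c\,\tau(3L).$$

Proposition 8 with $b=7A$ gives $\tilde F\le C(\tau(3L)+\tilde D^\vartheta)$. Let $\beta=2-1/\vartheta\in(0,1)$. Considering which of the two terms is larger, we deduce
$$\tilde F\le C\big(\tau(3L)+\tilde D\tilde F^{\beta-1}\big).$$
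By (15) and $F'=-D$,
$$(\ell^n\tilde F^\beta)'=o(1)\tilde F-\beta\tilde D\tilde F^{\beta-1}.$$
The last three displays give $(N+\ell^n\tilde F^\beta)'\le-c\tilde F$ for almost every large $t$. So $\tilde F$ is integrable in time, and $\ell$ is bounded by (15).

**Step 5: bounded $\ell$ implies a finite $n$-th moment.** Now $\rho$ and $I$ are bounded. Let $L=2A\sup\ell$. By (15), $\tau(L)$ tends to zero and is integrable in time. For $S\ge L$ put
$$g(s)=\min((s-2L)_+,S)^{\lambda+1},\qquad\psi_S(x)=\int_0^{|x|}g,\qquad w(x)=\frac{\min(|x|,S)^{\lambda+1}}{|x|}.$$
The constants below are independent of $S$. We have $\operatorname{div}\zeta_g\ge c\,w1_{|x|>3L}$ and
$$|\zeta_g(x)-\zeta_g(y)|\le Cw(x)|x-y|\,1_{|x|>2L}\quad\text{for }|y|\le|x| .$$

In the double integral in (3), pairs with $|y|\le|x|/2$ contribute at most $C\tau(L)$, because $w\le|x|^\lambda$. Each remaining pair lies in one of the annuli $\{2^jL<|\cdot|\le2^{j+2}L\}$, $j\ge0$, on which $w$ is comparable to a constant. Applying (2) on each annulus gives
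$$\frac d{dt}\int\psi_S\rho\ge c\int_{|x|>3L}w\rho^m-C\tau(L)-C\tau(L)^{2-m}\int_{|x|>L}w\rho^m\ge-C'\tau(L)$$
for $t\ge t_1$, with $t_1$ independent of $S$.

For fixed $S$ we have $\int\psi_S\rho(t)\le S^{\lambda+1}\sqrt{I\tau(L)}\to0$. Hence
$$\int\psi_S\rho(t_1)\le C'\int_{t_1}^\infty\tau(L)\,dt .$$
Letting $S\to\infty$ shows that $\rho(t_1)$, and therefore $\rho_0$, has finite $n$-th moment. ∎

## 9. Proof of Theorem 2

Let $d=3$, $K=1/|x|$ and $m\ge3/2$. We use three known facts, valid for all $m>4/3$.

- The solution is global and uniformly bounded [BRB, LM].
- $F$ is bounded below at fixed mass, and minimising sequences converge in $L^1$ to minimisers, up to subsequences and translations [L].
- The minimisers of mass $M$ are the translates of $U_M$. So are the bounded densities of mass $M$ that solve $\nabla f^m=f\nabla K*f$ [CHVY, KY, CCH2].

In particular $\int_0^\infty D\,dt<\infty$. Put
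$$V=\int\rho\,v\cdot x=\tfrac12I',\qquad G(r)=\iint_{|x-y|>r}\frac{\rho(x)\rho(y)}{|x-y|}.$$

**Lemma 9.** *For admissible $\rho$ and all $r>0$,*
$$V+c\,G(r)\le C\big(r^{-2}+r\sqrt D\big),\tag{16}$$
*where $c,C>0$ depend only on $m$, $M$ and an upper bound for $\rho$.*

*Proof.* Fix $e$, and call a chord *long* if its length exceeds $r$. On the other chords, (7) gives
$$\langle x_ev_e\rangle_J\le z_e\langle\partial_eK*\rho\rangle_J+r\langle|v|\rangle_J .$$
On a long chord, integration by parts gives
$$\langle x_ev_e\rangle_J\le\langle x_e\partial_eK*\rho\rangle_J+\langle p(\rho)\rangle_J .$$

Form $\tilde\pi$ from $\pi$ by replacing each long chord with its points, viewed as segments of length zero. Then (6) also holds for $\tilde\pi$. Let $\rho_e\le\rho$ be the density carried by the long chords. Integrating the two inequalities and symmetrising, we get
$$\int\rho\,x_ev_e+\frac12\iint(z-z')_e\Gamma_K\,d\tilde\pi d\tilde\pi\le r\sqrt{MD}+\int\rho_e\,p(\rho).\tag{17}$$

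For two segments of length at most $r$, all differences $(x-y)_e$ lie within $r$ of $(z-z')_e$. If one of them has modulus at least $2r$, none has the opposite sign. Together with (5), this gives
$$(z-z')_e\Gamma_K\ge\frac12\Big\langle\Big\langle\frac{(x-y)_e^2}{|x-y|^3}1_{|(x-y)_e|\ge2r}\Big\rangle_{x\in J}\Big\rangle_{y\in J'}.$$
Use (6) and average this lower bound over $e$. The double integral in (17) then contributes at least $c\,G(4r)$.

If $J(x,h)$ is long and $0<s\le r/2$, then $h<\max(\rho(x+se),\rho(x-se))$. Therefore
$$\rho_e(x)\le\frac4r\int_{r/4}^{r/2}\big(\rho(x+se)+\rho(x-se)\big)\,ds .$$
Since $m\ge3/2$ and $\rho$ is bounded, $p(\rho)\le C\rho^{1/2}\le\varepsilon r^2\rho+C/(\varepsilon r^2)$ for every $\varepsilon>0$. After averaging over $e$, the last term of (17) is at most $C\varepsilon G(r/4)+C/(\varepsilon r^2)$.

Choose $\varepsilon$ small and rename $4r$ as $r$. For some $c_0>0$ and all $r>0$ we obtain
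$$V+c_0G(r)\le2^{-9}c_0G(r/16)+C\big(r^{-2}+r\sqrt D\big).$$
Apply this at radius $16^{-j}r$, multiply by $2^{-9j}$ and sum over $j\ge0$. The terms in $G$ telescope, since $G\le2W<\infty$. The other series converge, since $2^{-9}16^2<1$. This gives (16). ∎

**End of the proof.** Optimising (16) in $r$ gives $I'\le CD^{1/3}$. Since $D$ is integrable, Hölder's inequality yields $I(T)=o(T^{2/3})$.

Integrating (16) over $[T,2T]$ with $r=T^{1/6}$ gives $\int_T^{2T}G(T^{1/6})\,dt\le CT^{2/3}$. We can therefore choose admissible times $t_T\in[T,2T]$ at which
$$G(T^{1/6})\le CT^{-1/3},\qquad D=o(T^{-1}),\qquad|V|\le\sqrt{ID}=o(T^{-1/6}).$$
At these times, Hölder's inequality gives
$$\iint_{|x-y|>T^{1/6}}\rho(x)\rho(y)\le G(T^{1/6})^{2/3}(2MI)^{1/3}=o(1).$$
For $r\le T^{1/6}$, inequality (16) gives, uniformly in $r$,
$$\iint_{r<|x-y|\le2r}\rho(x)\rho(y)\le2rG(r)\le\frac Cr+r\,o(T^{-1/6}).$$
Summing over dyadic $r$, we conclude that for every $r_0\geq1$,
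$$\limsup_{T\to\infty}\iint_{|x-y|>r_0}\rho(t_T,x)\rho(t_T,y)\le\frac C{r_0}.$$

So the densities $\rho(t_T)$ are tight up to translations. They are also bounded and equicontinuous. Hence a translated subsequence converges in $L^1\cap L^\infty$ to some $f$ of mass $M$. Since $D(t_T)\to0$, $f$ is stationary, and so it is a translate of $U_M$.

By monotonicity, $F(t)\to F[U_M]$ as $t\to\infty$. Every sequence $\rho(t_k)$ with $t_k\to\infty$ is therefore minimising. This gives convergence to $U_M$ in $L^1$ up to translations, and equicontinuity makes it uniform. ∎
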